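\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\cosoc}{\mathrm{cosoc}}
\newcommand{\mvw}{^{\mathrm{MVW}}}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\sra}{\twoheadrightarrow}

\begin{document}

\title{A branching law for Arthur packets and the non-tempered Gan--Gross--Prasad conjecture for Fourier--Jacobi models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bessel and Fourier--Jacobi models in Arthur packets of $p$-adic orthogonal, unitary, symplectic and metaplectic groups. For a relevant pair of Arthur parameters, we show that two representations of the M{\oe}glin--Atobe construction admit a model as soon as their data satisfy one linear equation for each pair of matched summands. For regular parameters we prove that all models arise in this way, and we count them. We deduce that the $L$-packet of every relevant pair contains a unique member with a Fourier--Jacobi model, as predicted by Gan, Gross and Prasad.
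\end{abstract}

\section{Introduction}
Let $\F$ be a finite extension of $\Q_p$ and let $\E/\F$ be a field extension of degree at most $2$. We consider non-degenerate spaces $V$ and $W$ over $\E$ of one of two kinds.
\begin{itemize}
\item[(B)] They are quadratic or hermitian, and $V$ lies in the Witt tower of the sum of $W$ and a fixed anisotropic line. In the quadratic case $\dim V$ is odd.
\item[(FJ)] They are symplectic or skew-hermitian and lie in the same Witt tower.
\end{itemize}
Either space may be the larger one. We write $G(V)$ and $G(W)$ for the isometry groups, except that $G(V)$ is the metaplectic group in the symplectic case. In \cite{GGP12} a group $H$ and a representation $\xi$ of $H$ are attached to this situation. Here $H$ is the semidirect product of the smaller group with a unipotent subgroup of the larger one, and $\xi$ is a generic character, tensored in case (FJ) with a Weil representation $\omega$. For orthogonal groups we tensor $\xi$ with $1\oplus\det$ and identify $\pi$ with $\pi\otimes\det$. This amounts to working with special orthogonal groups up to outer automorphisms. A pair $(\pi,\sigma)$ of irreducible representations of $G(V)$ and $G(W)$ is \emph{distinguished} if
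\[\Hom_H(\pi\otimes\sigma^\vee,\xi)\neq0.\]
All pure inner forms are considered at once.

Distinguished tempered pairs are determined by root numbers. This was conjectured in \cite{GGP12} and proven in \cite{Wal}, \cite{BP} in case (B), and by means of the theta correspondence in \cite{GI16}, \cite{Ato18} in case (FJ). Local components of automorphic representations need not be tempered, and are governed by Arthur parameters $M=\bigoplus\rho\boxtimes S_a\boxtimes S_b$. Following \cite{GGP20}, a pair $(M,N)$ of Arthur parameters for $G(V)$ and $G(W)$, normalized as in Section~\ref{S:classical}, is \emph{relevant} if it is a direct sum of \emph{elementary pairs}
\[(\rho\boxtimes S_a\boxtimes S_b,\ \rho\boxtimes S_a\boxtimes S_{b'}),\qquad b,b'\ge0,\quad |b-b'|=1.\]
Gan, Gross and Prasad conjectured that the $L$-packet attached to a relevant pair contains a unique distinguished member. For general linear groups their conjecture is a theorem of Chan \cite{Chan}. In case (B), existence and uniqueness were recently proven by Chen, Chong and Wang \cite{CCW}, granting certain properties of Arthur packets. They also obtain a converse for co-tempered parameters.

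The $L$-packet is however only a part of the Arthur packet $\Pi_M\times\Pi_N$. The introduction of \cite{GGP20} asks which members of the whole packet are distinguished, and how many there are, and reports that no precise prediction could be found. This question is our subject.

To a summand $\rho\boxtimes S_a\boxtimes S_b$ of good parity we attach the \emph{block}
\[X=\{\tfrac{a-b}2,\tfrac{a-b}2+1,\ldots,\tfrac{a+b}2-1\}.\]
A \emph{signature} of $X$ is an integer $d\equiv b \bmod 2$ with $|d|\le b$. The construction of M{\oe}glin, in the form given by Atobe, attaches to each choice $d=(d_j)$ of signatures of the blocks of $M$ a representation $\pi_M(d)$, which may be zero. We recall it in Section~\ref{S:construction}. The signs of the $d_j$ are normalized by root numbers in Section~\ref{S:sign}. The two blocks $X_j,X'_j$ of an elementary pair interlace, and we call their union a \emph{chain}.

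\begin{theorem}\label{T:main}
Let $(M,N)$ be relevant. For each $\rho$, number the chains of good parity $j=1,2,\ldots$ so that their minima do not decrease. If
\begin{equation}\label{E:star}
d_j+d'_j=(-1)^{j-1}\qquad\text{for all $\rho$ and $j$,}
\end{equation}
and $\pi_M(d)$, $\pi_N(d')$ are non-zero, then $(\pi_M(d),\pi_N(d'))$ is distinguished.
\end{theorem}

One solution of \eqref{E:star} always lies in the $L$-packet. This gives the next theorem, which is new in case (FJ) and recovers the result of \cite{CCW} in case (B).

\begin{theorem}\label{T:Lpacket}
Let $(M,N)$ be relevant, with associated $L$-parameters $\phi_M,\phi_N$. In both cases \emph{(B)} and \emph{(FJ)}, the $L$-packet of $(\phi_M,\phi_N)$ contains exactly one distinguished pair. It is given by the root number character of \cite{GGP12}.
\end{theorem}

Call $M$ \emph{regular} if it has good parity, its blocks are pairwise disjoint for each $\rho$, and $a\ge b+3$ for all summands. For such parameters we obtain a complete branching law. In particular, the prediction of \cite[\S7]{GGP20} that a distinguished pair lies in the packet of some relevant pair holds for them.

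\begin{theorem}\label{T:converse}
Let $M$ and $N$ be regular.
\begin{enumerate}
\item A pair in $\Pi_M\times\Pi_N$ is distinguished if and only if it equals $(\pi_{M'}(d),\pi_{N'}(d'))$ for some relevant pair $(M',N')$ and some solution of \eqref{E:star}.
\item If $(M,N)$ is relevant, then $\Pi_M\times\Pi_N$ contains exactly $\prod\max(b,b')$ distinguished pairs, the product running over the elementary pairs.
\end{enumerate}
\end{theorem}

Our starting point is the method by which Howe duality is proven in \cite{GT} and \cite{Dro}: one filters an induced representation by orbits and controls the smaller orbits by highest derivatives. The filtration needed here is that of M{\oe}glin and Waldspurger \cite{MW}. We first treat chains which are far apart, and then slide them into place, as M{\oe}glin does with blocks. To keep track of Langlands data we describe Jacquet functors by derivations of a Clifford algebra. We were guided by the analogy with real unitary groups, \emph{cf.} \cite{DHXZ}, and by the behavior of their branching laws under translation functors \cite{KS}.

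We close with two remarks on the scope of these results. First, we expect Theorem~\ref{T:converse}(1) to hold for all parameters, but we do not prove this. Second, the non-zero $\pi_M(d)$ are known to be the members of $\Pi_M$ if $a\ge b$ for all summands \cite{Moe}, \cite{MR}, and for every $M$ if the group is symplectic, split odd orthogonal \cite{Ato22} or metaplectic \cite{JChen}. In the other cases Theorem~\ref{T:main} should be read as a statement about the representations defined in Section~\ref{S:construction}. This does not affect Theorems~\ref{T:Lpacket} and~\ref{T:converse}.

\section{Preliminaries}
All representations are smooth and complex. Parabolic induction and Jacquet functors are normalized.

\subsection{The general linear group}\label{S:GL}
Put $G_n=\mathrm{GL}_n(\E)$ and $\nu=|\det|_\E$. Let $\tau^*={}^c\tau^\vee$ be the conjugate dual of $\tau$. The letter $\rho$ denotes a unitary cuspidal representation, or its parameter, and $\rho_x=\rho\nu^x$. To a segment $[x,y]=[x,y]_\rho$ we attach
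\[\delta[x,y]=\soc(\rho_y\times\dots\times\rho_x),\qquad Z[x,y]=\soc(\rho_x\times\dots\times\rho_y).\]
The segment \emph{begins} at $x$, \emph{ends} at $y$ and has \emph{center} $\frac{x+y}2$. The representations $\delta$ of unlinked segments commute under $\times$.

The Bernstein--Zelevinsky derivatives $\tau^{(j)}$ satisfy the Leibniz rule. By \cite{Zel} and \cite{LM}, the non-zero derivatives
\begin{itemize}
\item of $\delta[x,y]$ are the $\delta[x',y]$ with $x\le x'\le y+1$;
\item of $Z[x,y]$ are $Z[x,y]$ and $Z[x,y-1]$;
\item of $\cosoc(\delta[x,y]\times\delta[x-1,y-1])$ are the $\cosoc(\delta[x',y]\times\delta[x-1,y-1])$ with $x\le x'\le y+1$.
\end{itemize}
If $\tau$ is irreducible, so is its last non-zero derivative, whose twist by $\nu^{1/2}$ we denote by $\tau^-$. If $\tau$ is the Speh representation of $\rho\boxtimes S_a\boxtimes S_b$, then $\tau^-$ is that of $\rho\boxtimes S_a\boxtimes S_{b-1}$.

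\subsection{Classical groups}\label{S:classical}
We let $V$ and $W$ vary in their Witt towers and speak of the two \emph{sides}. In case (FJ), let $\mu$ be the unitary character of $G_n$, or of its cover, which appears in the Schr\"odinger model of $\omega$. On the side of $V$ we then let $\tau\rtimes\pi$ be induced from $\tau\mu\otimes\pi$, and for unitary groups we twist parameters by $\mu^{-1}$. In all cases the parameters of the two sides are now conjugate self-dual of opposite signs.

We write $\tau\otimes\pi'\le r(\pi)$ if $\tau\otimes\pi'$ is a subquotient of a Jacquet module of $\pi$. Jacquet modules of induced representations are given by the Geometric Lemma \cite{Tad}, \cite{HM}. The MVW-involution is an exact covariant functor. On the side of $W$ it satisfies $(\tau\rtimes\sigma)\mvw={}^c\tau\rtimes\sigma\mvw$, and $\sigma\mvw=\sigma^\vee$ for irreducible $\sigma$. On both sides it shows, for irreducible representations, that
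\begin{equation}\label{E:mvw}
\pi\hra\tau\rtimes\pi'\iff\tau^*\rtimes\pi'\sra\pi.
\end{equation}

Let $K$ be the sum of the rational Grothendieck groups of one side. For $\rho=\rho^*$ and $x\in\frac12\Z$, let $\Jac_x\pi\in K$ be the coefficient of $\rho_x$ in the Jacquet module of $\pi$. We usually suppress $\rho$. The operators $\Jac_x$ and $\Jac_y$ commute unless $|x-y|=1$, and
\begin{equation}\label{E:tadic}
\Jac_x(\delta[y,z]\rtimes\pi)=\delta[y,z]\rtimes\Jac_x\pi+1_{z=x}\,\delta[y,z-1]\rtimes\pi+1_{y=-x}\,\delta[y+1,z]\rtimes\pi.
\end{equation}

We view an $L$-parameter $\phi$ as a multiset of segments which is stable under conjugate duality. The \emph{position} $x$ belongs to the side whose parameters have the sign of $\rho\boxtimes S_{2|x|+1}$. Thus $x$ and $x+\frac12$ belong to different sides. We say that $\phi$ has \emph{good parity} if all its segments have $\rho=\rho^*$ and consist of positions of its side.

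We use the following properties of the local Langlands correspondence \cite{Art}, \cite{Mok}, \cite{KMSW}, \cite{MR}, \cite{GS}.
\begin{enumerate}
\item[(L1)] The irreducible representations are the quotients $L(\phi,\eta)$ of the standard modules $S(\phi,\eta)$. Here $\eta$ assigns a sign to each distinct segment $\delta$ of center $0$ and good parity. The only coincidence is that of $\eta$ with $\delta\mapsto(-1)^{\dim\delta}\eta(\delta)$ when $\E=\F$. For tempered $\phi$, the representation $\delta[-x,x]\rtimes L(\phi,\eta)$ is the direct sum of the tempered representations attached to the extensions of $\eta$.

\item[(L2)] The multiset of all $\rho_x$ occurring in the segments is the same for all subquotients of a standard module. This follows from the compatibility with Plancherel measures \cite{GS}, \cite{GI16}.

\item[(L3)] For tempered $\phi$, we have $\Jac_xL(\phi,\eta)=0$ unless $x\ge0$ and $[-x,x]\in\phi$. For tempered $\phi_1,\phi_2$ of good parity put
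\[R(\phi_1,\phi_2)=\sum_\eta\Big(\prod_{\delta\in\phi_2}\eta(\delta)\Big)L(\phi_1\oplus\phi_2,\eta).\]
If $\phi_1$ and $\phi_2$ are multiplicity free and $x\ge1$, then
\[\Jac_xR(\phi_1,\phi_2)=R(\phi_1^x,\phi_2)+R(\phi_1,\phi_2^x).\]
Here $\phi_i^x$ arises by replacing $[-x,x]$ with $[-x+1,x-1]$, and the term is omitted if $[-x,x]\notin\phi_i$. This is the compatibility of the endoscopic character identities with Jacquet functors \cite{Hir}, \cite{Xu17}; for metaplectic groups see \cite{Luo}, \cite{FChen}, \cite{JChen}.

\item[(L4)] If no two segments of $\phi$ are linked, then $S(\phi,\eta)$ is irreducible \cite{MW}, \cite{GI16}, \cite{Ato18}.

\item[(L5)] Write an Arthur parameter as $M=M_0\oplus M_1\oplus M_1^*$, where $M_0$ is its part of good parity. Let $\tau_{M_1}$ be the product of the Speh representations attached to $M_1$. Then $\tau_{M_1}\rtimes\pi$ is irreducible for $\pi\in\Pi_{M_0}$, and $\tau_{M_1}\rtimes L(\phi_{M_0},\eta)=L(\phi_M,\eta)$ \cite[\S6]{Moe}, \cite{MR}, \cite{JChen}.
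\end{enumerate}
The \emph{norm} of $\phi$, or of $L(\phi,\eta)$, is $\sum\dim(\rho)(y-x+1)(x+y)^2$, summed over the segments $[x,y]_\rho$ of positive center. Up to a constant it is the squared length of the Langlands exponent. By Langlands' lemma, all subquotients of the kernel of $S(\phi,\eta)\sra L(\phi,\eta)$ have smaller norm than $\phi$.

\subsection{Derivatives}
Let $\pi$ be irreducible and let $k$ be maximal with $\Jac_x^k\pi\ne0$. There is a unique irreducible $D_x\pi$ with $\pi\hra\rho_x^{\times k}\rtimes D_x\pi$, and $\Jac_x^k\pi$ is a multiple of it. We call $k$ the \emph{order} of $D_x\pi$. If $x\ne0$, then $\Jac_x^k\pi=k!\,D_x\pi$, and $\pi$ is determined by $k$ and $D_x\pi$. These facts follow from \eqref{E:tadic} and Frobenius reciprocity, \emph{cf.} \cite{AM}.

We write $n_x(\pi)$ for the number of segments of the parameter of $\pi$ which end at $x$. The next lemma is a simple case of the formulas of \cite{AM}. We prove it because we need it for more groups.

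\begin{lemma}\label{L:truncate}
Let $\pi=L(\phi,\eta)$ be of good parity with $n_{x-1}(\pi)=0$. If $x\in\{0,\frac12\}$, assume that $[-x,x]\notin\phi$. Then $D_x\pi$ has order $n_x(\pi)$ and equals $L(\phi',\eta)$. Here $\phi'$ arises by deleting $x$ from the segments ending at $x$, and $-x$ from their duals.
\end{lemma}
\begin{proof}
We have $\pi=\soc(\delta_1\times\dots\times\delta_t\rtimes\pi_0)$ with $\pi_0$ tempered. The $\delta_i$ are the segments of negative center, and they may be ordered by increasing ends or by increasing beginnings. It suffices to embed $\pi$ into $\rho_x^{\times n_x(\pi)}\rtimes I'$, where $I'$ is such an induced representation for $(\phi',\eta)$. Indeed $\Jac_xI'=0$, and by Frobenius reciprocity $\Jac_x^{n_x(\pi)}\pi$ then contains $\soc(I')$.

If $x\le\frac12$, all segments ending at $x$ have negative center. Order by ends. From right to left, use $\delta[y,x]\hra\rho_x\times\delta[y,x-1]$ and move $\rho_x$ to the front. This is possible since no segment to its left ends at $x-1$ or begins at $x+1$.

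If $x\ge1$, order by beginnings. No segment begins at $-x+1$. For the $k$ factors beginning at $-x$ we use, from left to right, $\delta[-x,y]\hra\delta[-x+1,y]\times\rho_{-x}$ and move $\rho_{-x}$ next to $\pi_0$. By (L4), $\rho_{-x}^{\times k}\rtimes\pi_0\cong\rho_x^{\times k}\rtimes\pi_0$.

Put $m=n_x(\pi_0)$. The formula for $\Jac_x$ in Proposition~\ref{P:clifford} below, whose proof uses only (L1), (L3) and \eqref{E:tadic}, gives $\Jac_x^m\pi_0=m!\,\pi_0'$, with $\pi_0'$ the tempered part of $L(\phi',\eta)$. So $\pi_0\hra\rho_x^{\times m}\rtimes\pi'_0$. Move $\rho_x^{\times(k+m)}$ to the front, and then treat the $\delta_i$ ending at $x$ as before. The remaining segments have negative center and are still ordered by beginnings.
\end{proof}

A parameter of good parity, and its representations, are called \emph{positive} if all segments end at positions $\ge0$. Such a parameter consists of \emph{arcs} $\{x,y\}$ with $0\le x<y$, by which we mean pairs $[-x,y],[-y,x]$, and of \emph{tempered points} $x$, by which we mean segments $[-x,x]$. The ends of all segments are its \emph{points}, and their multiset is its \emph{weight}.

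\begin{lemma}\label{L:weight}
All irreducible subquotients of a positive standard module are positive of the same weight.
\end{lemma}
\begin{proof}
Suppose a subquotient has a segment with negative end, and let $x$ be the smallest such end. By Lemma~\ref{L:truncate} it is not killed by $\Jac_x$, which contradicts \eqref{E:tadic} and (L3). For a positive parameter and $x\ge 0$, the number $n_x$ is the multiplicity of $\rho_x$ minus that of $\rho_{x+1}$. Now use (L2).
\end{proof}

\subsection{Bessel and Fourier--Jacobi models}
For representations of finite length put $\B(\pi,\sigma)=\Hom_H(\pi\otimes\sigma\mvw,\xi)$, and call $(\pi,\sigma)$ distinguished if this space is non-zero. It is finite-dimensional by the multiplicity one theorems, see \cite[\S\S14--16]{GGP12}. Every statement of this subsection also holds with the sides exchanged, by the same proof.

Call $(V,W)$ \emph{basic} if $\dim V-\dim W$ is $1$ in case (B) and $0$ in case (FJ). The following two lemmas are in the spirit of \cite[\S1]{MW} and \cite[\S\S15--16]{GGP12}.

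\begin{lemma}\label{L:filtration}
Let $(V,W)$ be basic and let $\tau\rtimes\pi$ be a representation of $G(V)$, with $\tau$ a representation of $G_k$. Then the $G(W)$-representation $(\tau\rtimes\pi)\otimes\xi^\vee$ has a filtration with subquotients
\[\nu^{1/2}\tau^{(j)}\rtimes Y_j,\qquad 0\le j\le k,\]
where the invariant forms on $Y_j\otimes{\sigma'}\mvw$ are $\B(\pi,\sigma')$ for every $\sigma'$.
\end{lemma}
\begin{proof}
Let $U$ be the isotropic $k$-space whose stabilizer we induce from. In case (B), $G(W)$ has at most two orbits on isotropic $k$-spaces. Those contained in $W$ form the closed orbit, which gives the term $j=0$. This term is zero if there are none. In case (FJ), realize $\omega$ on Schwartz functions on $U^*$ with values in the smaller Weil representation. Evaluation at $0$ gives the term $j=0$.

In both cases the kernel is compactly induced from a group which acts on $U$ through the stabilizer of a non-zero linear form, that is, through the mirabolic subgroup of $G_k$. The Bernstein--Zelevinsky filtration of $\tau$ now gives the terms $j\ge1$. Here $Y_j$ is compactly induced from $\pi\otimes\xi^\vee$ on the group $H$ of corank $2j-1$ in case (B) and $2j$ in case (FJ). A comparison of modulus characters gives the factor $\nu^{1/2}$ in each term.
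\end{proof}

By Shapiro's lemma, the homology of $(A\rtimes Y)\otimes\sigma\mvw$ is the homology of the Levi subgroup with coefficients in $A\otimes Y\otimes r(\sigma\mvw)$. For $A$ of finite length it therefore vanishes in all degrees, unless some $\tau'\otimes\sigma'\le r(\sigma)$ is such that $\tau'^*$ has the cuspidal support of a subquotient of $A$.

\begin{lemma}\label{L:characters}
For characters $\chi_i,\chi'_i$ of $\E^\times$ in general position, the space
\[\B_{s,t}=\B(\chi_1\times\dots\times\chi_s\rtimes\pi,\ \chi'_1\times\dots\times\chi'_t\rtimes\sigma)\]
is isomorphic to $\B(\pi,\sigma)$.
\end{lemma}
\begin{proof}
If the spaces at $(s,t)$ are basic, then $\B_{s,t}\cong\B_{s',t}$ for $s'\le s$, because only the term $j=k$ of Lemma~\ref{L:filtration} has homology. The same holds with the sides exchanged. In case (B) these relations connect all $(s,t)$.

In case (FJ) it remains to see that $\B(\chi\rtimes\pi,\sigma)\cong\B(\pi,\sigma)$ if $\dim V=\dim W+2$. Then $H$ is the Jacobi group fixing an isotropic vector $v$. We apply the exact functor of coinvariants of $-\otimes\omega^\vee$ under the Heisenberg group to the filtration of $\chi\rtimes\pi$ by $H$-orbits on isotropic lines. The line $\E v$ contributes zero, since the center acts trivially there. The other lines in $v^\perp$ contribute a representation induced from a fixed twist of $\chi$ on $G_1$, which has no homology against $\sigma$. The Heisenberg group acts simply transitively on the remaining lines, and they contribute $\pi\otimes\omega^\vee$.
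\end{proof}

\begin{prop}\label{P:branch}
Let $\tau$ be an irreducible representation of $G_k$.
\begin{enumerate}
\item Suppose $\B(\tau\rtimes\pi,\sigma)\ne0$. Then either $\tau$ is generic and $\B(\pi,\sigma)\ne0$, or there are $j<k$, an irreducible subquotient $\tau'$ of $\nu^{1/2}\tau^{(j)}$ and an irreducible $\sigma'$ with $\tau'^*\otimes\sigma'\le r(\sigma)$ and $\B(\pi,\sigma')\ne0$.
\item If $\B(\pi,\sigma)\ne0$, then $\B(\tau\rtimes\pi,\tau^-\rtimes\sigma)\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
Characters in general position commute with $\tau$ and preserve irreducibility under $\rtimes$. By Lemma~\ref{L:characters} we may thus assume that the spaces are basic. Then (1) follows from Lemma~\ref{L:filtration}.

For (2), twist $\tau$ and $\tau^-$ by $z^{\mathrm{val}\det}$. Let $\mathcal M$ be the resulting module of coinvariants over $\C[z^{\pm1}]$. Its fiber at $z=1$ is dual to the space in question. We filter by Lemma~\ref{L:filtration}, and then filter $r(\tau^-\rtimes\sigma)$ by the Geometric Lemma.

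In a given piece, a part of $\tau^-$ of degree $k_1$ enters $G_{k-j}$ unchanged, and a part of degree $k_3$ enters dualized. A central uniformizer of $G_{k-j}$ acts on this piece with generalized eigenvalues in $\C^\times z^{k-j+k_1-k_3}$. Since $k_3\le\deg\tau^-\le k-j$, the exponent is positive except for the single piece with $k_3=\deg\tau^-=k-j$. Central elements act trivially on homology, so the homology of every other piece is killed by a non-zero polynomial. The coinvariants of the exceptional piece are free of rank $\dim\B(\pi,\sigma)$.

Thus $\mathcal M$ is isomorphic to this free module modulo the Serre subcategory of modules killed by a non-zero polynomial. Hence $\mathcal M$ modulo torsion is non-zero and finitely generated, and therefore free. So every fiber of $\mathcal M$ is non-zero.
\end{proof}

Let $D_{\le y}$ be the composite of the $D_x$ with $x\le y$, applied in increasing order of $x$. Let $D$ be the composite over all $x$ and all $\rho=\rho^*$.

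\begin{lemma}\label{L:lower}
Let $(\pi,\sigma)$ be a distinguished pair of irreducible representations of good parity. Then $(D_x\pi,\sigma')$ is distinguished for a constituent $\sigma'$ of $\Jac_{x-1/2}^i\sigma$, where $i\ge0$ is at most the order of $D_x\pi$. In particular, $(D_{\le y}\pi,D_{\le y}\sigma)$ and $(D\pi,D\sigma)$ are distinguished.
\end{lemma}
\begin{proof}
By \eqref{E:mvw}, $\rho_{-x}^{\times k}\rtimes D_x\pi\sra\pi$. Apply Proposition~\ref{P:branch}(1). For the last claim, note that when $D_x$ is applied on one side, the other side is killed by $\Jac_{x-1/2}$, so that $i=0$.
\end{proof}

\begin{lemma}\label{L:remove}
Let $\sigma$ be a subquotient of a standard module with parameter $\phi'$.
\begin{enumerate}
\item If $\delta[x,y]\otimes\sigma'\le r(\sigma)$ with $x\le y$ and $x+y<0$, then $\phi'$ has a segment $[x',y']$ with $x'\le x\le y'\le y$.
\item Let $x+y\ge0$, and suppose that $\phi'$ has no segment $[x',y']$ with $x'>x$ and $y'>y$. Then $\B(\delta[x,y]\rtimes\pi,\sigma)\ne0$ implies $\B(\pi,\sigma)\ne0$.
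\item The tempered parts of a distinguished irreducible pair are distinguished.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the Geometric Lemma, $\delta[x,y]$ is a subquotient of a product of final pieces of non-tempered segments of $\phi'$ and of a factor $\tau_0$ from a Jacquet module of the tempered part. If $\rho_x$ lies in one of the former, we are done. The representation $\tau_0$ is generic with multiplicity free cuspidal support, so it is a product of commuting $\delta$'s. If it contained $\rho_x$, then some $\delta[x,y']$ with $y'\le y$ would occur in a Jacquet module of the tempered part. This contradicts Casselman's criterion.

(2) Otherwise Proposition~\ref{P:branch}(1) gives $\delta[x''+\frac12,y+\frac12]^*\otimes\sigma'\le r(\sigma)$ with $x\le x''\le y$. Apply (1) and pass to the dual segment.

(3) This is due to \cite{MW} for orthogonal groups. The two standard modules are distinguished, and (2) removes their segments in order of decreasing center.
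\end{proof}

\begin{lemma}\label{L:count}
Let $(\pi,\sigma)$ be a distinguished pair of positive irreducible representations, all of whose points are at least $\frac32$. If $\Jac_{x+1}\pi=0$, then $n_{x+1}(\pi)\le n_{x+1/2}(\sigma)$.
\end{lemma}
\begin{proof}
Put $s=n_{x+1}(\pi)$ and $t=n_x(\pi)$, and assume $s>0$. By Lemma~\ref{L:truncate} we have $t>0$, so $x\ge\frac32$. Apply $D_{\le x-1}$ to both representations. This lowers all points $\le x-1$ by one and preserves the condition $\Jac_{x+1}\pi=0$. We may thus assume $n_{x-1}(\pi)=0$, and then $\Jac_{x+1}^s\Jac_x^t\pi\ne0$ by Lemma~\ref{L:truncate}.

Hence $\pi\hra\tau\rtimes\pi'$ for irreducible $\tau,\pi'$, where $\tau$ has cuspidal support $t\rho_x+s\rho_{x+1}$. The Zelevinsky multisegment of $\tau$ cannot contain $[x+1,x+1]$, since $\Jac_{x+1}\pi=0$. So $\tau=Z[x,x+1]^{\times s}\times\rho_x^{\times(t-s)}$. Every non-zero derivative of $\tau^*$ retains all $s$ copies of $\rho_{-x-1}$.

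By \eqref{E:mvw} and Proposition~\ref{P:branch}(1), some word in $\Jac_{x\pm1/2}$ with $s$ letters $\Jac_{x+1/2}$ does not kill $\sigma$. For $y\ge1$, the operator $\Jac_y$ changes the weight by moving one point from $y$ to $y-1$, by \eqref{E:tadic}, (L1), (L3) and Lemma~\ref{L:weight}. Thus $n_{x+1/2}(\sigma)\ge s$.
\end{proof}

\section{A Clifford algebra}
\subsection{The sign rule}\label{S:sign}
From now on we fix, for each $\rho=\rho^*$ and each side, the parity of the number of points. For given $M$ and $N$ it is that of the total size of the blocks. None of our operations on positive representations changes these parities.

\begin{lemma}\label{L:kappa}
There are signs $\kappa_\rho$, one for each $\rho$ and each side, with the following property. A tempered pair of good parity is distinguished if and only if its characters can be chosen so that, at every point $x$ of either side,
\[\eta(x)=\kappa_\rho(-1)^{\#\{\text{points of the other side below }x\}}.\]
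\end{lemma}
\begin{proof}
By \cite{Wal}, \cite{BP}, \cite{GI16}, \cite{Ato18}, a tempered pair is distinguished if and only if the characters of $\pi$ and $\sigma^\vee$ are as follows. Let $\delta$ be a summand of one of their parameters and let $\phi'$ be the other parameter. If $\E\neq\F$, then $\eta(\delta)=\epsilon(\delta\otimes\phi')$, for a suitable additive character of $\E/\F$. If $\E=\F$, this root number is multiplied by $\det\phi'(-1)^{\dim\delta/2}$ for symplectic $\delta$, and by $\det\delta(-1)^{\dim\phi'/2}$ for orthogonal $\delta$. For metaplectic groups one replaces $\phi'$ by $\phi'\oplus1$. Passing from $\sigma^\vee$ to $\sigma$ changes $\eta(x)$ by a sign which depends only on $\rho$.

The formula $\epsilon(\varrho\boxtimes S_n)=\epsilon(\varrho)^n\det(-\mathrm{Frob}\mid\varrho^{I})^{n-1}$ shows, for summands of opposite sides, that
\[\epsilon\big((\rho\boxtimes S_a)\otimes(\rho'\boxtimes S_c)^\vee\big)=\epsilon(\rho\otimes\rho'^\vee)^{ac}\cdot\begin{cases}(-1)^{\min(a,c)}&\rho'=\rho,\\1&\rho'\ne\rho.\end{cases}\]
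If $\rho'=\rho$, then $a\not\equiv c\bmod2$, so the last factor is $(-1)^a$ for $a<c$ and $-(-1)^a$ for $c<a$. Up to a constant, these factors give the stated sign. The extra summand $1$ only changes the constant.

The remaining factors form the same recipe for the restrictions of $\delta$ and $\phi'$ to the Weil group. Add two copies of some $\rho'$ to one of these restrictions. If $\E\ne\F$ the recipe is unchanged, as all root numbers are signs. If $\E=\F$, the identity $\epsilon(\varrho\oplus\varrho^\vee)=\det\varrho(-1)$ shows that it changes at most by the character $(-1)^{\dim\delta}$, which is immaterial by (L1). So these factors depend only on $\rho$ and on the fixed parities.
\end{proof}

Fix a side. Let $\Cl_\rho$ be the $\Q$-algebra with generators $e_x^+,e_x^-$ and central generators $u_{xy}=u_{yx}$, indexed by the positions $\ge0$ of this side, subject to
\[e_x^\pm e_y^\pm+e_y^\pm e_x^\pm=0,\qquad e_x^+e_y^-+e_y^-e_x^+=u_{xy}.\]
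It is a Clifford algebra over the polynomial ring in the $u_{xy}$. A basis over $\Q$ is given by the \emph{monomials}: a product of $u_{xy}$ with $x<y$, times a word $e_{x_1}^{s_1}\cdots e_{x_n}^{s_n}$ with $x_1\le\dots\le x_n$, in which $s_{i+1}=-s_i$ whenever $x_{i+1}=x_i$.

To a monomial in $\Cl=\bigotimes_\rho\Cl_\rho$ with the fixed parities we attach a positive standard module. It has an arc $\{x,y\}$ for each factor $u_{xy}$, and tempered points $x_i$ with
\[\eta(x_i)=\kappa_\rho(-1)^{i-1}s_i.\]
We call $s_i$ the \emph{sign} of $x_i$, and use the same notation for an element of $\Cl$ and its image in $K$. If $\E=\F$, let $\iota$ be the automorphism of $\Cl$ exchanging $e_x^+$ and $e_x^-$ whenever $\rho\boxtimes S_{2x+1}$ has odd dimension. Otherwise let $\iota=1$. By (L1), two monomials have the same image exactly when they agree up to $\iota$. Note that $\iota=1$ on the side of $V$.

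Lemma~\ref{L:kappa} now becomes the following \emph{sign rule}. A tempered pair of good parity is distinguished if and only if it comes from two monomials such that, for each $\rho$, the signs of both sides together, read in increasing order of position, are $+,-,+,-,\dots$

\begin{prop}\label{P:clifford}
For $x\ge1$, the operator $\Jac_x$ is induced by the derivation $\partial_x$ of $\Cl_\rho$ which replaces one index $x$ by $x-1$ in all possible ways.
\end{prop}
\begin{proof}
Multiplication by $u_{yz}$ corresponds to $\delta[-y,z]\rtimes-$, by (L1) also for $y=z$. By \eqref{E:tadic}, both operators obey the Leibniz rule with respect to it. Put $f_y=e_y^++e_y^-$ and $g_y=e_y^+-e_y^-$. Over the ring of the $u_{yz}$, the algebra is spanned by the products $g_Jf_I$, where $I$ and $J$ are sets and each product is taken in increasing order. So it suffices to treat these.

Every $f_y$ anticommutes with every $g_z$. For multisets $I,J$, sort the word $g_Jf_I$ by position, and let $i_1,\dots,i_m$ be the places of the letters $g$. Sorting produces the sign $(-1)^{\binom m2}\prod_l(-1)^{i_l-1}$. In the expansion of the sorted word, the monomial with signs $(s_i)$ has coefficient $\prod_ls_{i_l}=\prod_l\kappa_\rho(-1)^{i_l-1}\eta(x_{i_l})$. Hence $g_Jf_I$ equals $R(\phi_I,\phi_J)$ times the sign $\kappa_\rho^m(-1)^{\binom m2}$, with one such sign for each $\rho$. This sign depends only on $m=|J|$, so the claim is (L3).
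\end{proof}

\subsection{Alternating elements}
For a set $X=\{x_1<\dots<x_b\}$ and $p+q=b$, put
\[\theta_{p-q}(X)=\frac1{p!\,q!}\sum_{w\in\mathfrak S_b}\mathrm{sgn}(w)\,e^+_{x_{w(1)}}\cdots e^+_{x_{w(p)}}e^-_{x_{w(p+1)}}\cdots e^-_{x_{w(b)}}.\]
We set $\theta_d(X)=0$ for $|d|>b$. For an ordered family $X=(X_j)$, one for each $\rho$, put $\Theta_d(X)=\bigotimes_\rho\theta_{d_1}(X_1)\theta_{d_2}(X_2)\cdots$. The involution $\iota$ acts on signatures by changes of sign, and $\iota\Theta_d=\pm\Theta_{\iota d}$.

Say that $X_j$ is \emph{free} at $x$ if $x\in X_j$ and $x-1\notin X_j$. If it is not, then $\partial_x\theta_d(X_j)=0$. Suppose exactly $k$ sets are free at $x\ge1$, and let $\tilde X$ arise by replacing $x$ with $x-1$ in them. Then
\begin{equation}\label{E:move}
\partial_x^k\Theta_d(X)=k!\,\Theta_d(\tilde X),\qquad\partial_x^{k+1}\Theta_d(X)=0.
\end{equation}
So if $\pi=\sum c_d\Theta_d(X)$ is irreducible, then $\sum c_d\Theta_d(\tilde X)$ is zero or $D_x\pi$. We call this the \emph{move} at $x$.

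The next identity is the analogue of Xu's change of order formula \cite{Xu21}.

\begin{lemma}\label{L:swap}
If $X_1\subseteq X_2$, then $\theta_{d_1}(X_1)\theta_{d_2}(X_2)=\pm\theta_{d_2+2d_1}(X_2)\theta_{-d_1}(X_1)$.
\end{lemma}
\begin{proof}
Let $b=|X_2|$. The element $\theta=\sum_qz^q\theta_{b-2q}(X_2)$ is the antisymmetrized product of the vectors $e_x^++ze_x^-$, $x\in X_2$. Each of them therefore commutes with $\theta$ up to $(-1)^{b-1}$. The vector $e_x^+-ze_x^-$ anticommutes with all of them, so it commutes with $\theta$ up to $(-1)^b$. Adding and subtracting these relations and comparing coefficients gives
\[e_x^\pm\theta_d(X_2)=(-1)^{b-1}\theta_{d\pm2}(X_2)e_x^\mp\qquad(x\in X_2).\]
Apply this to each letter of $\theta_{d_1}(X_1)$.
\end{proof}

Let $X$ be a block of size $b$ with signature $d$, and put $l=\frac{b-|d|}2$. Let $m_d(X)$ be the monomial in which the $i$-th smallest and the $i$-th largest point form an arc for $i\le l$, while the remaining points, the \emph{core}, are tempered of sign $\mathrm{sgn}(d)$. For a family let $m_d(X)$ be the ordered product. If this is a monomial, let $L(X,d)$ be the corresponding Langlands quotient. From now on $T$ is an integer which is large compared with all other data.

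\begin{lemma}\label{L:leading}
Consider blocks whose points are $T+O(1)$.
\begin{enumerate}
\item For a single block, $\theta_d(X)=\pm m_d(X)+(\text{monomials of smaller norm})$.
\item For a family whose centers $c_j$ do not decrease, let $\phi$ be the $L$-parameter attached to the Arthur parameter with these blocks. Modulo monomials of smaller norm than $\phi$, the element $\Theta_d(X)$ is $\pm m_d(X)$ if all $|d_j|\le1$, and $0$ otherwise. In the first case $m_d(X)$ is zero or has parameter $\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat each $\rho$ separately. The norm of a monomial is $2T\dim(\rho)\sum(x-y)^2+O(1)$, summed over its arcs, so it suffices to compare these sums. When a word is sorted, an arc $\{y,x\}$ arises from a letter at $x$ standing to the left of a letter of opposite sign at $y<x$. If these come from $X_j$ and $X_k$, then $j\le k$, and so
\[(x-y)^2\le\big((x-c_j)-(y-c_k)\big)^2\le2(x-c_j)^2+2(y-c_k)^2.\]
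Equality holds only if $c_j=c_k$ and $x+y=2c_j$.

In (1) there are at most $l$ arcs, so the maximum is attained only at $m_d(X)$. This monomial arises exactly once from the expansion $\theta_d(X)=\sum\pm e_I^+e_{X\setminus I}^-$ over subsets $I$.

In (2) the sum is at most $2\sum_j\sum_{x\in X_j}(x-c_j)^2$, which is its value for $\phi$. Equality forces every non-central point to lie on an arc which is symmetric about its center. The upper points of the last block can only be joined within that block. Hence the same holds for its lower points. By induction all arcs stay within their blocks, and we conclude by (1).
\end{proof}

A family of blocks, or of chains, is \emph{separated} if its $j$-th member lies at $t_jT+O(1)$ for integers $0<t_1<t_2<\cdots$. As the only exception, we allow two consecutive members to be the same single point. A point of a block is \emph{inner} if it is not its minimum. For a separated family, let $K_0$ be spanned by the monomials of the given weight whose arcs stay within blocks. These have norm $O(T)$, while all other monomials of this weight have norm of order $T^3$. Hence, by Lemma~\ref{L:weight}, $K_0$ is spanned by irreducible representations.

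\begin{lemma}\label{L:separated}
Let $X$ be separated.
\begin{enumerate}
\item Let $x$ be inner and $v\in K_0$ with $\Jac_xv=0$. Then $\Jac_x$ kills every irreducible representation occurring in $v$.
\item The irreducible representations in $K_0$ killed by $\Jac_x$ for all inner $x$ are the $L(X,d)$. Moreover
\begin{equation}\label{E:expansion}
L(X,d)=\pm\Theta_d(X)+\sum_{e\ne d,\iota d}c_e\Theta_e(X).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $n_x=1$, the operator $\Jac_x$ sends the irreducible representations which it does not kill to pairwise distinct irreducible representations.

(2) Under the group $\mathrm{GL}_2$ acting on the indices $x-1$ and $x$, our weight space lies in a sum of copies of $\mathrm{Sym}^2$ and $\Lambda^2$. So an element is killed by $\partial_x$ exactly when it is alternating in $x-1$ and $x$. The common kernel is thus spanned by the antisymmetrizations of monomials over all blocks. These vanish if the monomial has an arc, and are multiples of the $\Theta_e(X)$ otherwise.

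By Lemma~\ref{L:leading}(1), a non-zero $\Theta_e(X)$ has $\pm m_e(X)$ as its only term of largest norm. So $L(X,e)$ occurs in it and lies in the kernel by (1). Conversely, an irreducible representation has its standard module as its only term of largest norm. If it lies in the kernel, this term must be some $m_d(X)$, and \eqref{E:expansion} follows.
\end{proof}

\subsection{The representations $\pi_M(d)$}\label{S:construction}
Let $M$ be of good parity, with blocks $X_j$ ordered so that their minima do not decrease. Empty blocks may be inserted anywhere. Start from the representation $L((X_j+jT)_j,d)$ and write it as $\sum c_e\Theta_e((X_j+jT)_j)$ by \eqref{E:expansion}.

A block is lowered by one step through the moves at its points, in increasing order. We lower the second block to $X_2+T$, then the third to $X_3+T$, and so on. At each move only the block being lowered is free. By \eqref{E:move} we obtain
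\begin{equation}\label{E:piT}
\pi_T(d)=\sum_ec_e\Theta_e(X+T),
\end{equation}
which is zero or irreducible.

We put $\pi_M(d)=D^T\pi_T(d)$, provided that $\pi_T(d)\ne0$ and that $D^T$ deletes $T$ exponents from both ends of every segment. Otherwise we put $\pi_M(d)=0$. This is the representation of \cite[\S3]{Ato22} with $l_j=\frac{b_j-|d_j|}2$. For general $M$ we put $\pi_M(d)=\tau_{M_1}\rtimes\pi_{M_0}(d)$, in the notation of (L5).

If $M$ is regular, Lemma~\ref{L:truncate} applies to every step. Then $\pi_M(d)=L(X,d)=\sum c_e\Theta_e(X)$, and this representation is killed by $\Jac_x$ for all inner $x$.

\section{The branching law}
\subsection{Separated chains}
\begin{prop}\label{P:separated}
Let $(X_j\cup X'_j)$ be a separated family of chains, and let $d,d'$ satisfy \eqref{E:star}. Then $\pi=L(X,d)$ and $\sigma=L(X',d')$ form a distinguished pair.
\end{prop}
\begin{proof}
\emph{Step 1.} If $\E=\F$, we may assume that some chain is a single point on the side of $W$, with $\rho$ trivial. Indeed, add two equal such chains $\{y\}$ above all others, with the signs prescribed by \eqref{E:star}. Let $\sigma^\sharp$ be the resulting representation. As $\delta[-y,y]$ commutes with all arcs, $\sigma^\sharp$ is a quotient of the representation induced from $\delta[-y,y]$ and the standard module of $\sigma$. Comparing norms, it is a quotient of $\delta[-y,y]\rtimes\sigma$. By Lemma~\ref{L:remove}(2), if $(\pi,\sigma^\sharp)$ is distinguished, so is $(\pi,\sigma)$.

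We now observe that if $(L(X,e),\sigma)$ is distinguished, then $L(X,e)=\pi$, and likewise on the other side. Indeed, every chain contains an odd number of tempered points. So Lemma~\ref{L:remove}(3) and the sign rule imply \eqref{E:star} for the new pair, possibly after applying $\iota$ on the side of $W$. If $\sigma$ was replaced, this suffices. If $\pi$ was replaced, the one-point chain rules out $\iota d'$.

\emph{Step 2.} We argue by induction on the number of arcs. If there are none, the signs alternate by \eqref{E:star}, and the sign rule applies. Otherwise pick a chain containing an arc. By \eqref{E:star} its longer block contains an arc. Say this block is $Y=\{\beta,\dots,\alpha\}$ and belongs to $\pi$; the other case is identical.

Let $\pi^\circ$ arise by deleting the arc $\{\beta,\alpha\}$. The shortened chain has the same signatures, so $(\pi^\circ,\sigma)$ is distinguished by induction. By Proposition~\ref{P:branch}(2),
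\[\B(I,\sigma)\ne0\qquad\text{for }I=\delta[-\beta,\alpha]\rtimes\pi^\circ\in K_0.\]
By Step 1 and Lemma~\ref{L:separated}(2), it suffices to find an irreducible subquotient of $I$ which is distinguished with $\sigma$ and killed by $\Jac_x$ for all inner $x$. By \eqref{E:tadic}, $I$ itself is killed by these operators except for $x=\alpha$ and $x=\beta+1$.

\emph{Step 3.} Suppose $\alpha=\beta+1$, and let $\pi'$ be any irreducible subquotient of $I$ distinguished with $\sigma$. The point $\beta+\frac12$ of $\sigma$ is tempered. By the sign rule, the points $\beta,\alpha$ of $\pi'$ therefore form an arc or are tempered of equal sign. So the monomial of $\pi'$ has a factor $m_e(Y)$. Replacing it by $\theta_e(Y)$ gives an element of $K_0$ in which $\pi'$ occurs and which is killed by $\Jac_\alpha$. By Lemma~\ref{L:separated}(1), $\Jac_\alpha\pi'=0$.

\emph{Step 4.} Suppose $\alpha\ge\beta+2$. Let $\pi^\uparrow$ and $\pi^\downarrow$ arise from the Langlands data of $\pi^\circ$ by moving the point $\alpha-1$ to $\alpha$, respectively $\beta+1$ to $\beta$. By Lemma~\ref{L:truncate} and \eqref{E:mvw}, we have $\pi^\uparrow\hra\rho_\alpha\rtimes\pi^\circ$ and $\rho_{-\beta-1}\rtimes\pi^\downarrow\sra\pi^\circ$. This gives maps
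\begin{align*}
J^\uparrow&=\delta[-\beta,\alpha-1]\rtimes\pi^\uparrow\hra\delta[-\beta,\alpha-1]\times\rho_\alpha\rtimes\pi^\circ\sra I,\\
J^\downarrow&=\delta[-\beta-1,\alpha]\rtimes\pi^\downarrow\hra\delta[-\beta,\alpha]\times\rho_{-\beta-1}\rtimes\pi^\downarrow\sra I.
\end{align*}
By \eqref{E:tadic}, $\Jac_\alpha$ takes the same value $\delta[-\beta,\alpha-1]\rtimes\pi^\circ$ on both sides of the first inclusion. Likewise $\Jac_{\beta+1}$ takes the same value $\delta[-\beta,\alpha]\rtimes\pi^\downarrow$ on both sides of the second. Hence both operators kill the quotient $Q$ of $I$ by the images of $J^\uparrow$ and $J^\downarrow$.

The points $\alpha-\frac12$ and $\beta+\frac32$ are inner for $\sigma$, whereas $n_{\alpha-1}(\pi^\uparrow)=n_{\beta+1}(\pi^\downarrow)=0$. So $\B(\pi^\uparrow,\sigma)=\B(\pi^\downarrow,\sigma)=0$ by Lemma~\ref{L:count}. Since the chains are separated, Lemma~\ref{L:remove}(2) gives $\B(J^\uparrow,\sigma)=\B(J^\downarrow,\sigma)=0$. Thus $\B(Q,\sigma)\ne0$, and some irreducible subquotient of $Q$ is as required.
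\end{proof}

\subsection{Arbitrary relevant pairs}
\begin{proof}[Proof of Theorem~\ref{T:main}]
Assume first that $M$ and $N$ have good parity, with chains $C_j$. By Proposition~\ref{P:separated}, the pair attached to the chains $C_j+jT$ is distinguished. We bring these chains to $C_j+T$ by a sequence of moves. By \eqref{E:move}, the outcome on each side is \eqref{E:piT}, whatever the sequence. It is non-zero by assumption, so all intermediate elements are non-zero, and each move is a derivative $D_x$.

To lower some chains with common minimum $\gamma$ by one step, we make the moves at $x=\gamma,\gamma+\frac12,\dots$, each on its own side. When $x$ is reached, these chains have no point at $x-\frac12$ or $x-1$. Suppose that no block of another chain is free at $x$ or $x-\frac12$. Then the move affects only the chosen chains, and it preserves distinction by Lemma~\ref{L:lower}. Note that the blocks of a chain at rest with minimum $\beta$ are free only at $\beta$ and $\beta+\frac12$.

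Divide the $C_j$ into groups with the same minimum. We first collect each group at the height of its first member, where it is far from all other groups. Suppose some of its members already have the common minimum $\beta$, and lower the next member towards them. The above condition can fail only in the last step, at its first move $x=\beta+1$, where resting blocks may be free at $x-\frac12$.

Let $(\pi,\sigma)$ be the pair before this move, with $x$ on the side of $\pi$, say. The move still affects only one block. By Lemma~\ref{L:lower}, it preserves distinction unless $(D_x\pi,\sigma')$ is distinguished for a constituent $\sigma'$ of $\Jac_{\beta+1/2}\sigma$. Let $s$ be the number of collected chains with more than one point. Then
\[\Jac_{\beta+1}D_x\pi=0,\qquad n_{\beta+1}(D_x\pi)=s,\qquad n_{\beta+1/2}(\sigma')=s-1.\]
This contradicts Lemma~\ref{L:count}. So the groups can be collected.

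Next we lower each group as a whole to its final height, starting with the lowest group. If its current minimum is $\gamma$, the groups already in place have minima at most $\gamma-\frac32$. Their blocks are free only at positions $\le\gamma-1$, so all moves preserve distinction. Hence $(\pi_T(d),\pi_T(d'))$ is distinguished. By Lemma~\ref{L:lower}, so is its image under $D^T$.

Now let $(M,N)$ be any relevant pair. The multiplicity of each elementary pair is an alternating sum of multiplicities in $M$ and $N$. It is therefore invariant under conjugate duality, and even for conjugate self-dual pairs of the wrong sign. So in (L5) the pair $(M_0,N_0)$ is relevant, and we can choose $(M_1,N_1)$ to be a sum of elementary pairs. Apply Proposition~\ref{P:branch}(2) once for each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Lpacket}]
By Lemma~\ref{L:remove}(3) and the tempered case, at most one member is distinguished. Its character is the root number character of the tempered parts. This is also the character of $(\phi_M,\phi_N)$, since the non-tempered parts have the form $\varrho\oplus\varrho^*$. For the existence, (L5) and the last paragraph of the previous proof allow us to assume good parity.

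First order the chains by non-decreasing centers. Each chain has exactly one block of odd size. Give it the signature $(-1)^{j-1}$, and give the other block the signature $0$. This is a solution $(d^0,d'^0)$ of \eqref{E:star}. Chains with the same center are consecutive and have their odd blocks on the same side. So $m_{d^0}$ and $m_{d'^0}$ are non-zero.

Now sort the chains by their minima, exchanging only neighbors which are strictly out of order. In such a pair the first chain has the larger minimum and a center which is not larger, so it is contained in the second. Lemma~\ref{L:swap} thus applies on both sides. If the two sums $d_j+d'_j$ are $(s,-s)$ before the exchange, they are $(-s+2s,-s)=(s,-s)$ after it. We arrive at a solution $(d,d')$ of \eqref{E:star} in the order of Theorem~\ref{T:main}. Its entries are signatures, since the products $\Theta$ remain non-zero.

On the side of $M$ these exchanges give a bijection $e\mapsto e^0$ of integer vectors, commuting with $\iota$, such that $\Theta_e(X+T)$ is $\pm\Theta_{e^0}$ in the order by centers. Insert this into \eqref{E:piT} and apply Lemma~\ref{L:leading}(2). Modulo terms of smaller norm we obtain a combination of the $m_{e^0}$ with all $|e^0_j|\le1$. The non-zero ones are distinct for $e^0$ distinct modulo $\iota$. So $m_{d^0}$ has coefficient $\pm1$ by \eqref{E:expansion}.

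Thus $\pi_T(d)$ is non-zero, hence irreducible, with standard module $m_{d^0}$. Its parameter is $\phi_M$ with every segment extended by $T$ at both ends. Before each of the $T$ applications of $D$, all segments have length at least $3$. By Lemma~\ref{L:truncate}, each application deletes one exponent from both ends of every segment. Hence $\pi_M(d)$ is non-zero with parameter $\phi_M$. The same holds for $N$, and Theorem~\ref{T:main} finishes the proof.
\end{proof}

\subsection{Regular parameters}
\begin{proof}[Proof of Theorem~\ref{T:converse}]
(1) One direction is Theorem~\ref{T:main}. Conversely, let $\pi=L(X,d)$ and $\sigma=L(X',d')$ be distinguished. A block without arcs can be split into single points without changing the Langlands data. We do so, and call the remaining blocks \emph{long}. Let $Y=\{\beta,\dots,\alpha\}$ be a long block, say of $\pi$, whose hull $[\beta,\alpha]$ is maximal among the hulls of long blocks of both sides. Put $Y'=\{\beta+\frac12,\dots,\alpha-\frac12\}$. We claim that no arc of $\sigma$ leaves $Y'$, and that the data of $\sigma$ on $Y'$ have the form $m_e(Y')$.

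Delete, on both sides, the arcs with upper point $>\alpha$, in decreasing order of that point. Then delete the arcs with lower point $<\beta$, in increasing order of that point. Each time the segment in question can be moved to the front of its standard module, and Lemma~\ref{L:remove}(2) shows that the pair stays distinguished. It also stays regular, and $Y$ is untouched. By Lemma~\ref{L:count}, all of $Y'$ still consists of points of $\sigma$. So no arc of the original $\sigma$ leaves $Y'$. By maximality, every long block of $\sigma$ which meets $Y'$ lies in $Y'$.

Suppose $Y$ has at least two arcs. Then $\pi$ is now a quotient of some $\tau\rtimes\pi'$ with
\[\tau=\cosoc(\delta[-\beta,\alpha]\times\delta[-\beta-1,\alpha-1]).\]
By Proposition~\ref{P:branch}(1) and Section~\ref{S:GL}, a Jacquet module of $\sigma$ contains a subrepresentation of
\[\delta[-\alpha-\tfrac12,y]\times\delta[-\alpha+\tfrac12,\beta+\tfrac12]\]
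for some $y\le\beta-\frac12$. By Lemma~\ref{L:remove}(1) the first segment is empty, since no arc reaches above $\alpha$. The same lemma, applied to the second segment, shows that $\{\beta+\frac12,\alpha-\frac12\}$ is an arc of $\sigma$. We delete $\{\beta,\alpha\}$, then this arc, and repeat.

So we may assume that $Y$ has one arc. If its core is empty, then $Y'$ is a single tempered point. Otherwise the points of the core have equal signs. By Lemma~\ref{L:remove}(3) and the sign rule, the points of $Y'$ between them are tempered of the opposite sign. The two extreme points of $Y'$ either form an arc, or are both tempered and then also have the opposite sign. This proves the claim.

The sets $Y\cup Y'$ for the various maximal $Y$ are therefore disjoint chains. All other points are tempered, and we regard them as one-point chains. This defines a regular relevant pair $(M',N')$ and signatures with the Langlands data of $\pi$ and $\sigma$. Each chain has an odd number of tempered points, so the sign rule gives \eqref{E:star}.

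(2) The chains of $(M,N)$ are disjoint. By the sign rule and Theorem~\ref{T:main}, the distinguished pairs are those given by the solutions of \eqref{E:star}. Distinct solutions give distinct pairs, since $\iota=1$ on the side of $V$. In each chain the shorter block has $\max(b,b')$ signatures, and each of them determines a signature of the longer block.
\end{proof}

\end{document}
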